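# Zeros of Hecke zeta functions with groessencharacters, and primes in small discs

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove the expected asymptotic formula for the number of Gaussian primes in every disc with centre $z$ and radius $|z|^{5/9+\varepsilon}$, and in almost every disc of radius $|z|^{1/9+\varepsilon}$. The exponent previously known for every disc was Coleman's $7/12$. Our result holds in every number field, for boxes of arbitrary shape. It follows from a zero density estimate with exponent $9/4$ for Hecke's zeta functions with groessencharacters. This exponent is smaller than the value $30/13$ that Guth and Maynard obtained for the Riemann zeta function. The main step is a bound for the number of characters at which two Dirichlet polynomials are both large.

## 1. Introduction

Let $K$ be a number field of degree $n$, with ring of integers $\mathfrak O$. We let $v$ run over its archimedean places, and put $n_v=[K_v:\mathbb R]$, $K_\infty=\prod_vK_v$ and $G=K_\infty^\times$. We write $|x|_v$ for the ordinary absolute value of $x_v$, and $\mathcal Nx=\prod_v|x|_v^{n_v}$. The symbol $\mathcal N$ also denotes the norm of an ideal. A unitary character of $G$ has the form
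$$\psi(x)=\prod_v|x|_v^{it_v}\,(x_v/|x|_v)^{k_v},$$
with $t_v\in\mathbb R$, and with $k_v\in\{0,1\}$ or $k_v\in\mathbb Z$ according as $v$ is real or complex. We put $\|\psi\|_v=|t_v|+|k_v|$ and $\|\psi\|=\max_v\|\psi\|_v$.

By a *groessencharacter* we mean a unitary character $\chi$ of the group of fractional ideals such that $\chi((\alpha))=\chi_\infty(\alpha)$ for some character $\chi_\infty$ of $G$. Hecke [9] used the functions
$$\zeta(s,\chi)=\sum_{\mathfrak a}\chi(\mathfrak a)\,\mathcal N\mathfrak a^{-s}$$
to show that the primes of $\mathfrak O$ are evenly spread in $K_\infty$. For $K=\mathbb Q(i)$ the groessencharacters are the $\lambda^d\mathcal N^{it}$, where $\lambda^d((\alpha))=(\alpha/|\alpha|)^{4d}$.

We ask how small a region of $K_\infty$ can be shown to contain its proper share of primes. For $K=\mathbb Q$, Huxley [10] treated intervals of length $X^{7/12+\varepsilon}$ near $X$, using a zero density estimate with exponent $12/5$. Guth and Maynard [6] replaced these two numbers by $17/30$ and $30/13$. Chen, Gupta and Li [1] adapted their method to Dirichlet $L$-functions, obtaining the exponent $7/3$. Coleman [3] proved the counterpart of Huxley's theorem for imaginary quadratic fields, and general fields were treated by Duke [5] and Coleman [4]. We know of no published asymptotic formula with an exponent below $7/12$ for any $K\ne\mathbb Q$.

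Sieve methods reach smaller regions if only a lower bound is wanted. For Gaussian primes in discs, Harman, Kumchev and Lewis [7] obtained the exponent $0.53$, and Lewis [12] obtained $0.528$. Watt's weighted fourth moment estimate [16], which prompted the present paper, was intended as a step towards $0.525$. We are concerned with the asymptotic formula, and we do not improve these lower bound exponents.

Given $z\in G$ and numbers $\delta_v\in(0,1/2]$, put
$$\mathcal B(z)=\{x\in K_\infty:\ |x-z|_v\le\delta_v|z|_v\ \text{for all }v\},\qquad \delta=\prod_v\delta_v^{n_v}.$$
Let $\pi(\mathcal B(z))$ be the number of elements of $\mathfrak O\cap\mathcal B(z)$ that generate prime ideals. With the usual notation for the invariants of $K$, put $c_K=w_K/(2^{r_1}\pi^{r_2}h_KR_K)$.

**Theorem 1.** *Let $\varepsilon>0$, and let $X\to\infty$. If $\delta\ge X^{-4/9+\varepsilon}$ then, uniformly for $\mathcal Nz=X$, one has*
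$$\pi(\mathcal B(z))=(c_K+o(1))\,\frac{\operatorname{vol}\mathcal B(z)}{\log X}.\tag{1.1}$$
*If $\delta\ge X^{-8/9+\varepsilon}$, if $\Omega\subset G$ is a fixed compact set, and if $\mathcal N\xi=X$, then (1.1) holds for all $z\in\xi\Omega$ outside a set of volume $o(X)$.*

In particular, the number of Gaussian primes $\varpi$ with $|\varpi-z|\le r$ is asymptotic to $2r^2/\log|z|$ whenever $|z|^{5/9+\varepsilon}\le r\le|z|/2$.

Now let $T_v\ge1$ be given, and put
$$T=\prod_vT_v^{n_v},\qquad \mathcal F=\{\psi:\ \|\psi\|_v\le T_v\ \text{for all }v\}.$$
We always suppose that $T\ge2$. A zero $\beta+i\gamma$ of $\zeta(s,\chi)$ corresponds to a real zero $\beta$ of $\zeta(s,\chi\mathcal N^{-i\gamma})$. We therefore define $Z(\sigma)$ to be the number of pairs $(\beta,\chi)$, counted with multiplicity, such that $\beta$ is real, $\beta\ge\sigma$, $\chi_\infty\in\mathcal F$ and $\zeta(\beta,\chi)=0$.

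**Theorem 2.** *For $\varepsilon>0$ one has*
$$Z(\sigma)\ll_\varepsilon T^{9(1-\sigma)/4+\varepsilon}\qquad(1/2\le\sigma\le1),\tag{1.2}$$
$$Z(\sigma)\ll T^{9(1-\sigma)/4}\log^8T\qquad(0.99\le\sigma\le1).\tag{1.3}$$

Thus the functions $\zeta(s,\lambda^d)$ with $|d|\le D$ have, between them, $O_\varepsilon(D^{9(1-\sigma)/2+\varepsilon})$ zeros with $\beta\ge\sigma$ and $|\gamma|\le D$.

The bound (1.3) needs only classical methods. The bound (1.2) depends on our third theorem. Embed the positive reals diagonally in $G$, and fix a compact set $\Omega\subset G$. By a *polynomial of length $N$* we mean a function
$$A(\psi)=N^{-1/2}\sum_{\kappa\in\mathfrak O\cap N^{1/n}\Omega}a_\kappa\psi(\kappa),\qquad|a_\kappa|\le1.\tag{1.4}$$
A set of characters is *separated* if any two of its members satisfy $\|\psi\overline{\psi'}\|\ge1$.

**Theorem 3.** *Let $M,N,P\ge1$, with $MN\le T$, and let $U,V,\varepsilon>0$. Let $A$ and $B$ be polynomials of lengths $N$ and $M$, respectively. Suppose that $|A(\psi)|^2\ge U$ and $|B(\psi)|^2\ge V$ at each of the $R$ members of a separated set $\mathcal S\subset\mathcal F$. Then*
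$$R\ll_\varepsilon T^\varepsilon\left(\frac{MNP}{UV}+\frac{(MN^2PT)^{1/2}+T(N/P)^{1/2}}{U^2V}+\frac{(NT)^{2/3}(T+M^2P^2)^{1/3}}{(U^2V)^{4/3}}\right).\tag{1.5}$$

**Remarks 4.** The choice $B=A$, $P=T^{1/2}/N$ gives
$$R\ll_\varepsilon T^\varepsilon\left(T^{1/2}NU^{-2}+T^{3/4}NU^{-3}+TN^{2/3}U^{-4}\right)\qquad(N\le T^{1/2}).\tag{1.6}$$
Write $U=N^{2\sigma-1}$ and take $N=T^{3/8}$, which is the critical length for Theorem 2. Then (1.6) improves on the fourth moment bound $TU^{-2}$ for every $\sigma>2/3$. For $K=\mathbb Q$, the theorem of Guth and Maynard, applied to $A^2$, does so for $\sigma>7/10$.

Our proof of Theorem 3 is a variant of the cubic trace method of [6]. We take three things from that paper: Poisson summation without stationary phase, the integration over a common scaling of three variables, and the sorting of fractions by their highest common factor.

We depart from [6] in three ways.

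- The three sums are not all of the same length.
- One of the three copies of $\mathcal S$ is replaced by the weight $|A|^2$. The Fourier transform of this weight is concentrated near fractions $\kappa_1/\kappa_2$, so a divisor bound can do the work of the equidistribution and additive energy estimates of [6].
- Each large value is counted $P$ times, through multiplication by all integers of norm about $P$. This is an old device; see, for example, Heath-Brown [8].

The closest earlier work appears to be the recent preprint [17]. It uses a mixed cubic trace to prove a large values estimate for short polynomials over number fields, with applications to exponential sums over primes and to moments. We know it only in summary. We claim no priority for the mixing of lengths, and special cases of Theorem 3 may be contained in it.

Zero-free half-planes have lately been announced for characters of finite order [13, 15]. There are also reports (see [18]) of claimed proofs of the Riemann hypothesis for Dirichlet $L$-functions and Dedekind zeta functions. The latter would supersede the case $K=\mathbb Q$ of Theorems 1 and 2. None of these statements covers characters such as $\lambda^d$ with $d\neq0$, and we make no use of them.

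Sections 2 and 3 contain known results, in the form needed for unequal $T_v$. In Sections 4 and 5 we deduce Theorems 1 and 2 from Theorem 3. That theorem is proved in Sections 6–8.

**Notation.** Implicit constants may depend on $K$, on $\varepsilon$ and on fixed compact subsets of $G$. The letter $\Omega$ denotes such a subset, not always the same one. A *cell of size $L$* is a set $\xi\Omega$ with $\xi\in G$ and $\mathcal N\xi=L$.

We write $dx$ for Lebesgue measure on $K_\infty$, and put $d^\times x=dx/\mathcal Nx$ and $e(x)=\exp(2\pi i\operatorname{Tr}x)$. The inverse different of $K$ is $\mathfrak d^{-1}$.

The notation $Y\lesssim Y'$ means that $Y\ll_\varepsilon T^\varepsilon Y'$ for every $\varepsilon>0$. A contribution is *negligible* if it is $O(T^{-100})$. The letter $b$, as an exponent, denotes an arbitrarily large constant.

## 2. Known properties of the zeta functions

The function $\zeta(s,\chi)$ is entire unless $\chi=\mathcal N^{i\tau}$, when it has one simple pole, at $1+i\tau$. It satisfies Hecke's functional equation, and its analytic conductor is $O(T)$ when $\chi_\infty\in\mathcal F$. For such $\chi$, the general theory in [11, Chapter 5] shows that there are $O(\log T)$ zeros with $\Re s\ge-1/4$ and $|\Im s|\le1$, and that
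$$\frac{\zeta'}{\zeta}(-1/4,\chi)\ll\log T,\qquad \zeta(1/2,\chi)\lesssim T^{1/4}.\tag{2.1}$$
The approximate functional equation [11, Theorem 5.3] gives
$$\zeta(1/2,\chi)\ll T^\varepsilon+T^\varepsilon\sum_L\int_{-T^\varepsilon}^{T^\varepsilon}\Bigl|\sum_{L\le\mathcal N\mathfrak a<2L}\chi(\mathfrak a)\,\mathcal N\mathfrak a^{-1/2-\varepsilon-it}\Bigr|\,dt,\tag{2.2}$$
where $L$ runs over the powers of $2$ up to $T^{1/2+\varepsilon}$.

We also need Coleman's zero-free region [2]: there is a constant $c>0$, depending only on $K$, such that
$$\zeta(\beta,\chi)\ne0\quad\text{for}\quad\beta\ge1-c\,(\log W)^{-2/3}(\log\log W)^{-1/3},\quad\text{where } W=e^e+\|\chi_\infty\|.\tag{2.3}$$

Let $\mathcal X_0$ be the discrete group of groessencharacters with $\chi_\infty$ trivial on the positive reals. Every groessencharacter is uniquely of the form $\chi_0\mathcal N^{it}$ with $\chi_0\in\mathcal X_0$. Only $O(1)$ values of $\chi_0$ occur when $\chi_\infty$ is confined to a ball of radius $1$. Hence the pairs counted by $Z(\sigma)$ fall into $O(\log T)$ classes, in each of which the characters $\chi_\infty$ are distinct and separated. A separated subset of $\mathcal F$ has $O(T)$ members, so that
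$$Z(-1/4)\ll T\log T.\tag{2.4}$$

Finally, sums over ideals can be replaced by sums over integers. For each ideal class, fix an integral ideal $\mathfrak c$ in the inverse class. If $\mathfrak a$ lies in the given class and $\mathcal N\mathfrak a\asymp L$, then Dirichlet's unit theorem provides a generator $\alpha\in L^{1/n}\Omega$ of $\mathfrak{ac}$, and
$$\chi(\mathfrak a)=\overline{\chi(\mathfrak c)}\,\chi_\infty(\alpha).\tag{2.5}$$

## 3. Classical estimates for Dirichlet polynomials

**Lemma 5.** *Let $r_v,r_v'>0$, and let $u\in K_\infty$.*

*(a) A fractional ideal $\mathfrak a$ has $O(1+\mathcal N\mathfrak a^{-1}\prod r_v^{n_v})$ elements $\alpha$ with $|\alpha-u|_v\le r_v$ for all $v$.*

*(b) A non-zero integer of norm at most $T^{O(1)}$ has $\lesssim1$ divisors $\alpha\in\mathfrak O$ with $\max_v|\alpha|_v\le T^{O(1)}$.*

*(c) Consider the pairs $(\alpha,\beta)\in\mathfrak O^2$ with $|\beta|_v\le r_v$ and $|\alpha-u\beta|_v\le r_v'$ for all $v$. Either they all lie on one $K$-line through the origin, or there are $O(\prod(r_vr_v')^{n_v})$ of them.*

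*Proof.* For (a), subdivide the box at one place into pieces so small that any two points of a piece have a difference of norm less than $\mathcal N\mathfrak a$.

For (b), use the divisor bound for ideals, and note that each ideal has $O(\log^nT)$ generators of the permitted size.

For (c), suppose that two of the pairs are independent over $K$. Multiplying them by an integral basis, we see that a bounded dilate of the convex body in question contains $2n$ linearly independent points of the lattice $\mathfrak O^2$. By Blichfeldt's inequality, the number of lattice points in such a body is at most a constant times its volume. $\square$

**Lemma 6.** *There is a smooth function $k\ge0$ on $G$, with $k(u)=k(1/u)$ and $\int k\,d^\times u=1$, supported in*
$$\mathcal D=\{u:\ |u-1|_v\le1/(2T_v)\ \text{for all }v\},$$
*whose derivatives of order $j_v$ at the places $v$ are $O(T\prod T_v^{j_v})$, and for which the following holds. Let $\mathcal S\subset\mathcal F$ be separated, and let $\mathcal C$ be a cell of size $L$. Then, for all complex numbers $c_\psi$ and $a_\alpha$, all finite complex measures $\nu$ on $\mathcal C$, and all ideals $\mathfrak a$, one has*
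$$\int_{\mathcal C}\Bigl|\sum_{\psi\in\mathcal S}c_\psi\psi(u)\Bigr|^2d^\times u\ll\sum_{\psi\in\mathcal S}|c_\psi|^2,\tag{3.1}$$
$$\sum_{\psi\in\mathcal S}\Bigl|\int\psi\,d\nu\Bigr|^2\ll\iint k(x/y)\,d\nu(x)\,d\overline\nu(y),\tag{3.2}$$
$$\sum_{\psi\in\mathcal S}\Bigl|\sum_{\alpha\in\mathfrak a\cap\mathcal C}a_\alpha\psi(\alpha)\Bigr|^2\ll\Bigl(T+\frac L{\mathcal N\mathfrak a}\Bigr)\sum_\alpha|a_\alpha|^2.\tag{3.3}$$

*Proof.* For (3.1), majorise the indicator function of $\mathcal C$ by a translate of a fixed smooth function, and expand the square. The pair $\psi,\psi'$ contributes $O(|c_\psi c_{\psi'}|(1+\|\psi\overline{\psi'}\|)^{-b})$, which suffices.

Next take a smooth bump function $g\ge0$, of mass $1$, adapted to the box $|u-1|_v\le c/T_v$. If $c$ is a small enough constant then $|\int g\psi\,d^\times u|\ge1/2$ for all $\psi\in\mathcal F$. Apply the dual form of (3.1) to the multiplicative convolution $\nu*g$. This bounds the left side of (3.2) by a multiple of $\int|\nu*g|^2d^\times u$. That integral is the right side of (3.2), with $k(u)=\int g(w)g(wu)\,d^\times w$.

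Lastly, take $\nu$ to have mass $a_\alpha$ at each $\alpha$. By Lemma 5(a), the set $\alpha\mathcal D$ contains $O(1+L/(T\mathcal N\mathfrak a))$ elements of $\mathfrak a$. Hence (3.3) follows from (3.2). $\square$

The next lemma is the estimate of Halász, Montgomery and Huxley (see [10, 14]).

**Lemma 7.** *Let $\mathcal S\subset\mathcal F$ be a separated set with $R$ members, and let $L\ge1$. Then*
$$\sum_{\psi\in\mathcal S}\Bigl|\sum_{\alpha\in\mathfrak O\cap L^{1/n}\Omega}a_\alpha\psi(\alpha)\Bigr|^2\ll(L+RT^{1/2+\varepsilon})\sum_\alpha|a_\alpha|^2.\tag{3.4}$$
*If a polynomial $A$ of length $L\le T^2$ satisfies $|A|^2\ge U$ on $\mathcal S$, then*
$$R\lesssim LU^{-1}+\min\{TU^{-1},\,TLU^{-3}\}.\tag{3.5}$$

*Proof.* Put $\xi=L^{1/n}$. Let $h=\prod h_v\ge0$ be smooth and compactly supported on $G$, with $h=1$ on $\Omega$. By duality, (3.4) follows from the bound
$$\sum_{\alpha\in\mathfrak O}h(\alpha/\xi)\psi(\alpha)\ll L(1+\|\psi\|)^{-b}+T^{1/2+\varepsilon}\qquad(\|\psi\|_v\le2T_v).$$
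By Poisson summation, the left side is a constant multiple of
$$L\sum_{\mu\in\mathfrak d^{-1}}\int h(x)\psi(x)e(\xi\mu x)\,dx .$$
The term $\mu=0$ gives the first part of the bound. Integration by parts allows us to discard all $\mu$ except those with $|\xi\mu|_v\lesssim T_v$ for every $v$.

The local integral at $v$ is $O(|\xi\mu|_v^{-n_v/2})$. Indeed, a stationary point can occur only when $\|\psi\|_v\asymp|\xi\mu|_v$, and the eigenvalues of the Hessian are then of this size. So the remaining terms contribute
$$\ll L^{1/2}\sum_\mu\mathcal N\mu^{-1/2}\lesssim L^{1/2}(T/L)^{1/2},$$
which proves (3.4).

The bound $R\ll(L+T)/U$ follows from (3.3). For the other part of (3.5) we may suppose that $U$ is large, since $R\ll T$. Put $T^\theta=\min\{T,U^{2-8\varepsilon}\}$, and cover $\mathcal F$ by $O(T^{1-\theta})$ translates of the family with parameters $T_v^\theta$. A translation only changes the coefficients of $A$ by factors of modulus $1$. By (3.4), each translate contains $O(L/U)$ members of $\mathcal S$, and (3.5) follows. $\square$

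**Corollary 8.** *If $\chi$ runs over a set of groessencharacters whose components $\chi_\infty$ are distinct, separated and in $\mathcal F$, then $\sum_\chi|\zeta(1/2,\chi)|^4\lesssim T$.*

*Proof.* Use (2.2), (2.5) and Hölder's inequality. Then apply (3.3) and Lemma 5(b) to the square of each of the resulting sums. $\square$

## 4. Deduction of Theorem 1 from Theorem 2

Let $f$ be a fixed smooth majorant or minorant of the indicator function of $\{x:\max_v|x|_v\le1\}$, supported where $\max_v|x|_v\le3/2$. Put $F(u)=f(((u_v-1)/\delta_v)_v)$ and
$$\Theta(z)=\sum_{0\ne\alpha\in\mathfrak O}\Lambda((\alpha))F(\alpha/z),$$
where $\Lambda$ is the von Mangoldt function on ideals.

Higher powers of prime ideals contribute $O(X^{1/2}\log X)$ to $\Theta(z)$, and they contribute $O(\delta X^{1/2}\log X)$ on average over $z\in\xi\Omega$. We may take $f$ as close as we please, in $L^1$, to the indicator function. It is therefore enough to show that
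$$\Theta(z)=c_K\int F(x/z)\,dx+o(\delta X),\tag{4.1}$$
for each $z$ in the first part of the theorem, and in mean square in the second.

Put $\widetilde F(s,\chi)=\int F(u)\overline{\chi_\infty(u)}\,\mathcal Nu^s\,d^\times u$. For bounded real $\beta$, integration by parts gives
$$\widetilde F(\beta,\chi)\ll\delta\prod_v(1+\delta_v\|\chi_\infty\|_v)^{-b}.\tag{4.2}$$
Fourier inversion on $G/\mathfrak O^\times$, together with the orthogonality of the ideal class characters, gives
$$\Theta(z)=\frac{c_K}{2\pi i}\sum_{\chi\in\mathcal X_0}\int_{(2)}-\frac{\zeta'}{\zeta}(s,\chi)\,\overline{\chi_\infty(z)}\,\mathcal Nz^s\,\widetilde F(s,\chi)\,ds.$$
The constant is identified by replacing $\Lambda$ with $1$ and using the class number formula.

Take $T_v=X^{\varepsilon/2n}/\delta_v$, so that $X^{\varepsilon/2}\le T\le X$, and move the lines of integration to $\Re s=-1/4$. The pole at $s=1$ gives the main term of (4.1). By (2.1) and (4.2), the new integrals contribute $O(\delta X^{-1/4}T\log X)=o(\delta X)$. The zeros with $\chi_\infty\notin\mathcal F$ make a negligible contribution. What remains is $\delta X\,E(z)$, where
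$$E(z)=\sum_{(\beta,\chi)}c_{\beta,\chi}\,X^{\beta-1}\,\overline{\chi_\infty(z)}\,(\mathcal Nz/X)^\beta .$$
Here the sum is over the pairs counted by $Z(-1/4)$, and the coefficients $c_{\beta,\chi}$ are bounded and independent of $z$.

Clearly $E(z)\ll\sum X^{\beta-1}$. Expanding the square as in the proof of (3.1), we also have
$$\int_{\xi\Omega}|E(z)|^2d^\times z\ll\log X\sum_{(\beta,\chi)}X^{2\beta-2}.$$
Put $Q=X$ in the first part of the theorem, and $Q=X^2$ in the second. In both cases $T^{9/4}\le Q^{1-\varepsilon/2}$. Moreover
$$\sum_{(\beta,\chi)}Q^{\beta-1}\ll\log X\max_{-1/4\le\sigma\le1}Z(\sigma)Q^{\sigma-1}.$$

By (2.4), the bound (1.2) holds also for $\sigma<1/2$. Using it with a much smaller $\varepsilon$, we find that the maximum over $\sigma\le0.99$ is bounded by a negative power of $X$. For $\sigma>0.99$ we use (1.3), and note that (2.3) gives $Z(\sigma)=0$ unless $1-\sigma\gg(\log X)^{-3/4}$. The sum is therefore $O(\exp(-(\log X)^{1/5}))$, which proves (4.1). $\square$

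## 5. Deduction of Theorem 2 from Theorem 3

We may suppose that $T$ is large and, by (2.4), that $\sigma\ge5/9$. We discard the $O(\log^3T)$ pairs $(\beta,\chi)$ with $\chi=\mathcal N^{i\tau}$ and $|\tau|\le\log^2T$. At the cost of a factor $O(\log T)$, we restrict attention to one separated class of the remaining pairs.

Let $W\le Y$ be positive powers of $T$. Put
$$\mathcal M(s,\chi)=\sum_{\mathcal N\mathfrak a\le W}\mu(\mathfrak a)\chi(\mathfrak a)\,\mathcal N\mathfrak a^{-s},$$
and let $d(\mathfrak a)\chi(\mathfrak a)$ be the coefficients of $\zeta\mathcal M$. Then $d(\mathfrak O)=1$, and $d(\mathfrak a)=0$ for $1<\mathcal N\mathfrak a\le W$. In all cases $|d(\mathfrak a)|$ is at most the number of divisors of $\mathfrak a$.

Consider the integral of $\zeta(\beta+s,\chi)\mathcal M(\beta+s,\chi)\Gamma(s)Y^s$ along $\Re s=2$, and move the line to $\Re s=1/2-\beta$. The pole of $\Gamma$ at $0$ is cancelled by the zero of $\zeta$, and any pole of $\zeta$ makes a negligible contribution. Hence each pair satisfies either
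$$\int_{-\infty}^\infty|\zeta(1/2+it,\chi)|\,e^{-|t|}\,dt\gg Y^{\sigma-1/2}W^{-1/2},\tag{5.1}$$
or else, for one of $O(\log T)$ values of $N\in[W,Y\log^2T]$,
$$\Bigl|\sum_{N<\mathcal N\mathfrak a\le2N}d(\mathfrak a)e^{-\mathcal N\mathfrak a/Y}\chi(\mathfrak a)\,\mathcal N\mathfrak a^{-\beta}\Bigr|\gg\frac1{\log T}.$$

In the second case we expand $(\mathcal N\mathfrak a/N)^{-\beta}$ in powers of $\beta$. The terms of degree greater than $\log T$ are negligible. We then apply (2.5). After losing a further factor $O(\log^2T)$, we have a separated set $\mathcal S\subset\mathcal F$ on which
$$\Bigl|\sum_{\alpha\in\mathfrak O\cap N^{1/n}\Omega}a_\alpha\psi(\alpha)\Bigr|\gg\frac{N^\sigma}{\log T}.\tag{5.2}$$
The coefficients are independent of $\psi$, and satisfy $a_\alpha\lesssim1$ and $\sum|a_\alpha|^2\ll N\log^3T$. Put $R=|\mathcal S|$.

*Proof of (1.3).* Take $W=T^{0.53}$ and $Y=T^{1.1}$. For $\sigma\ge0.99$ the right side of (5.1) is at least $T^{0.274}$, so (5.1) is excluded by (2.1). Also $N^{2\sigma-1}\ge T^{0.519}$. Hence (3.4) and (5.2) give $R\ll N^{2-2\sigma}\log^5T$. Since $N\le T^{9/8}$, this proves (1.3).

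*Proof of (1.2).* Take $W=T^\eta$ and $Y=T^{1/2}$, where $\eta>0$ is small in terms of $\varepsilon$. Apply Corollary 8 with $T_v+2|t|$ in place of $T_v$. By Hölder's inequality, the number of pairs satisfying (5.1) is then $\lesssim T^{2-2\sigma+2\eta}$, which is acceptable.

By (5.2), there is a polynomial $A$ of length $N$ with $|A|^2\gtrsim N^{2\sigma-1}$ on $\mathcal S$. Write $N=T^\nu$, so that $\eta\le\nu\le9/16$, and put $\theta=9(1-\sigma)/4$. We must show that $R\lesssim T^\theta$.

Suppose that $j$ is a positive integer with $j\nu\in[a,9/8]$. Up to a factor $\lesssim1$, the power $A^j$ is a polynomial of length $N^j$. So (3.5) gives
$$R\lesssim T^\theta+\min\{T^{1+a(1-2\sigma)},\,T^{1+a(4-6\sigma)}\}.\tag{5.3}$$
The minimum is at most $T^\theta$ in each of the following cases:

- $a=3/4$, and either $\sigma\le2/3$ or $\sigma\ge7/9$;
- $a=27/32$ and $\sigma\le13/18$;
- $a=7/8$, and $\sigma$ is arbitrary.

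Some multiple of $\nu$ always lies in $[3/4,9/8]$. Some multiple lies in $[7/8,9/8]$ unless $\nu\in(3/8,7/16)$ or $\nu\in(9/32,7/24)$. In the last case $3\nu>27/32$. Only two cases therefore remain.

*Case 1: $3/8<\nu<7/16$ and $2/3\le\sigma\le7/9$.* The three terms in (1.6) are $\lesssim T^{e_1},T^{e_2},T^{e_3}$, where
$$e_1=\tfrac12+\nu(3-4\sigma),\qquad e_2=\tfrac34+\nu(4-6\sigma),\qquad e_3=1+\nu\bigl(\tfrac{14}3-8\sigma\bigr).$$
We have $e_1-e_2=\nu(2\sigma-1)-\frac14\le\frac{35}{144}-\frac14<0$. Both $e_2$ and $e_3$ are non-increasing in $\nu$. At $\nu=3/8$ one has $e_2=\theta$ and $e_3=\frac{11}4-3\sigma\le\theta$.

*Case 2: $9/32<\nu<7/24$ and $13/18\le\sigma\le7/9$.* Apply Theorem 3 with $B$ a suitable multiple of $A^2$, and with $M=N^2$ and $P=(T/N^3)^{1/2}$. The exponents of the three terms in (1.5) are now
$$e_1=\tfrac12+\nu\bigl(\tfrac92-6\sigma\bigr),\qquad e_2=\tfrac34+\nu\bigl(\tfrac{21}4-8\sigma\bigr),\qquad e_3=1+\tfrac\nu3(19-32\sigma).$$
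We have $e_1-e_2=\nu(2\sigma-\frac34)-\frac14\le\frac{203}{864}-\frac14<0$. Both $e_2$ and $e_3$ are decreasing in $\nu$. At $\nu=9/32$ one has $e_2=\theta-\frac3{128}$ and $e_3=\frac{89}{32}-3\sigma$. The latter is at most $\theta$, because $\sigma\ge17/24$.

Thus $R\lesssim T^\theta$ in every case. $\square$

## 6. A lemma needed for Theorem 3

From now on $\mathcal S\subset\mathcal F$ is a separated set with $R\ge1$ members.

**Lemma 9.** *Let $\Psi(u)=\sum_{\psi\in\mathcal S}\Psi_\psi\overline{\psi(u)}$, where $|\Psi_\psi|\le1$. Let $\alpha$ and $\beta$ run over the elements of $\mathfrak O$ in two cells, of sizes $I$ and $J$ respectively, and suppose that all of their conjugates are at most $T^{O(1)}$ in absolute value. Then, for $H>0$ and $y\in G$, one has*
$$\sum_\alpha\sum_\beta|\Psi(y\alpha/\beta)|^2\lesssim I\Bigl(J+\frac TH\Bigr)R+J(T+H^2)^{1/2}R^{3/2}.\tag{6.1}$$

*Proof.* We may absorb $y$ into the coefficients $\Psi_\psi$. Write $\mathfrak g=(\alpha)+(\beta)$.

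Consider first the pairs with $\mathcal N\mathfrak g\le I/H$. Apply (3.2) to measures carried by the corresponding points $\alpha/\beta$, and use duality. This shows that these pairs contribute $O(T\Delta R)$, where $\Delta$ is the maximum, over such pairs $(\alpha,\beta)$, of the number of such pairs $(\alpha',\beta')$ with $\alpha'/\beta'\in(\alpha/\beta)\mathcal D$.

The pairs $(\alpha',\beta')$ satisfy
$$|\beta'|_v\ll|\beta|_v,\qquad|\alpha'-(\alpha/\beta)\beta'|_v\ll|\alpha|_v/T_v .$$
By Lemma 5(c), either there are $O(IJ/T)$ of them, or they are all of the form $(\tau\alpha,\tau\beta)$ with $\tau\in K$. In the latter case $\tau\mathfrak g$ is an integral ideal of norm at most $I/H$. This ideal determines $\tau$ up to $O(1)$ possibilities, since $\tau$ lies in a fixed compact subset of $G$. Hence $\Delta\ll IJ/T+I/H$, which gives the first term in (6.1).

For the other pairs, fix $\beta$ and a divisor $\mathfrak g$ of $(\beta)$ with $\mathcal N\mathfrak g>I/H$. There are $\lesssim J$ such choices. By duality, there is a sum $D(\psi)=\sum_{\alpha\in\mathfrak g}d_\alpha\psi(\alpha)$, with $\alpha$ in the given cell and $\sum|d_\alpha|^2\le1$, such that
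$$\sum_{\alpha\in\mathfrak g}|\Psi(\alpha/\beta)|^2\le\Bigl(\sum_{\psi\in\mathcal S}|D(\psi)|\Bigr)^2\le R^{3/2}\Bigl(\sum_{\psi\in\mathcal S}|D(\psi)|^4\Bigr)^{1/2}.$$
The coefficients of $D^2$ are supported on elements of $\mathfrak g^2$ in a cell of size $I^2$. By Lemma 5(b), the sum of their squared moduli is $\lesssim1$. So (3.3) gives $\sum_\psi|D(\psi)|^4\lesssim T+H^2$, and we obtain the second term in (6.1). $\square$

## 7. The first half of the proof of Theorem 3

Put $L=MNP$. Applying (3.3) to $AB$ gives $R\lesssim T/(UV)$. This implies (1.5) when $L>T$, so we may suppose that $L\le T$.

Let $A$ be as in (1.4). For $\psi\in\mathcal S$ put
$$c_\psi=\frac{A(\psi)B(\psi)}{|A(\psi)B(\psi)|},\qquad\Psi_\psi=\frac{U^{1/2}c_\psi}{A(\psi)},$$
so that $|\Psi_\psi|\le1$. Define
$$C(u)=\sum_{\psi\in\mathcal S}c_\psi\overline{\psi(u)},\qquad\Psi(u)=\sum_{\psi\in\mathcal S}\Psi_\psi\overline{\psi(u)}.$$
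These functions are related by
$$N^{-1/2}\sum_\kappa a_\kappa\Psi(u/\kappa)=U^{1/2}C(u).\tag{7.1}$$

Put $\xi=L^{1/n}$ and $\xi'=(NP)^{1/n}$. Let $h\ge0$ be a fixed smooth function of compact support on $G$, equal to $1$ on a sufficiently large compact set.

Let $\omega$ be the counting measure on $\mathfrak O$ minus the multiple of Lebesgue measure for which $\mathfrak O$ has covolume $1$. Poisson summation shows that, for smooth $f$ of compact support, $\int f\,d\omega$ is a constant multiple of
$$\sum_{0\ne\mu\in\mathfrak d^{-1}}\int f(x)e(\mu x)\,dx.\tag{7.2}$$

We shall obtain lower and upper bounds for the quantity
$$\mathcal Q=\sum_{\ell\in\mathfrak O}h(\ell/\xi')\sum_{\psi\in\mathcal S}|A(\psi)F_\ell(\psi)|^2,\qquad\text{where}\quad F_\ell(\psi)=\int h(x/\xi)\,\Psi(x/\ell)\,\psi(x)\,d\omega(x).$$

**Lemma 10.** *For each $\varepsilon>0$ one has either $R\ll T^\varepsilon L/(UV)$ or $\mathcal Q\gg T^{-3\varepsilon}PR^3U^4V^2$.*

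*Proof.* Let $\mathcal P=\mathfrak O\cap P^{1/n}\Omega_0$, where the fixed compact set $\Omega_0$ is large enough that $|\mathcal P|\gg P$ for every $P\ge1$. For $p\in\mathcal P$ put
$$H_p(\psi)=N^{-1/2}\sum_\kappa a_\kappa F_{\kappa p}(\psi).$$
By (7.1),
$$\sum_{\psi\in\mathcal S}\overline{c_\psi\psi(p)}\,H_p(\psi)=U^{1/2}\int h(x/\xi)\,|C(x/p)|^2\,d\omega(x).\tag{7.3}$$

By (3.1), the continuous part of $\omega$ contributes $O(LR)$ to this integral. To treat the discrete part, write $A(\psi)B(\psi)=\sum_\gamma d_\gamma\psi(\gamma)$. Lemma 5(b) gives $\sum|d_\gamma|^2\ll T^\varepsilon$. Keeping only the points $x=p\gamma$, we see that the discrete part contributes at least
$$\sum_\gamma|C(\gamma)|^2\gg T^{-\varepsilon}\Bigl|\sum_\gamma\overline{d_\gamma}\,C(\gamma)\Bigr|^2=T^{-\varepsilon}\Bigl(\sum_{\psi\in\mathcal S}|A(\psi)B(\psi)|\Bigr)^2\ge T^{-\varepsilon}R^2UV.$$

Unless the first alternative of the lemma holds, the discrete part dominates. Cauchy's inequality, applied to (7.3), then gives
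$$\sum_{\psi\in\mathcal S}|H_p(\psi)|^2\gg T^{-2\varepsilon}R^3U^3V^2\qquad(p\in\mathcal P).$$

On the other hand $|H_p(\psi)|^2\ll\sum_\kappa|F_{\kappa p}(\psi)|^2$, and each $\ell$ has $O(T^\varepsilon)$ representations as $\kappa p$. Summing over $p$, and using $|A|^2\ge U$ on $\mathcal S$, we obtain the second alternative. $\square$

## 8. The second half of the proof of Theorem 3

**Lemma 11.** *One has*
$$\mathcal Q\lesssim(MN^2P^2T+NT^2)R+NPT(T+M^2P^2)^{1/2}R^{3/2}.\tag{8.1}$$

*Proof.* The product $A(\psi)F_\ell(\psi)$ is the integral of $\psi$ against a measure on a cell. So (3.2) bounds $\sum_\psi|A(\psi)F_\ell(\psi)|^2$ by a constant times the non-negative number
$$\frac1N\sum_{\kappa_1,\kappa_2}a_{\kappa_1}\overline{a_{\kappa_2}}\iint k\Bigl(\frac{\kappa_1x_1}{\kappa_2x_2}\Bigr)h\Bigl(\frac{x_1}\xi\Bigr)h\Bigl(\frac{x_2}\xi\Bigr)\Psi\Bigl(\frac{x_1}\ell\Bigr)\overline{\Psi\Bigl(\frac{x_2}\ell\Bigr)}\,d\omega(x_1)\,d\omega(x_2).$$
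Multiply by $h(\ell/\xi')$ and sum over $\ell$. Apply Poisson summation to $\ell$, and apply (7.2) to $x_1$ and $x_2$. This gives
$$\mathcal Q\ll\frac1N\sum_{\kappa_1,\kappa_2}\ \sum_{\substack{\mu_1,\mu_2,\mu_3\in\mathfrak d^{-1}\\ \mu_1\mu_2\ne0}}|\mathcal I(\kappa,\mu)|,\tag{8.2}$$
where, with $\mu\cdot x=\mu_1x_1+\mu_2x_2+\mu_3x_3$,
$$\mathcal I(\kappa,\mu)=\iiint h\Bigl(\frac{x_1}\xi\Bigr)h\Bigl(\frac{x_2}\xi\Bigr)h\Bigl(\frac{x_3}{\xi'}\Bigr)\Phi(x)\,e(\mu\cdot x)\,dx_1\,dx_2\,dx_3,$$
$$\Phi(x)=k\Bigl(\frac{\kappa_1x_1}{\kappa_2x_2}\Bigr)\Psi\Bigl(\frac{x_1}{x_3}\Bigr)\overline{\Psi\Bigl(\frac{x_2}{x_3}\Bigr)}.$$

The derivatives of $\Phi$ with respect to the variables $x_1/\xi$, $x_2/\xi$, $x_3/\xi'$, of total order $j_v$ at the places $v$, are $O(TR^2\prod T_v^{j_v})$. Integration by parts therefore lets us assume, with negligible error, that
$$|\mu_1|_v,\ |\mu_2|_v\lesssim T_v/\xi,\qquad|\mu_3|_v\lesssim T_v/\xi'\qquad\text{for all }v.\tag{8.3}$$

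Now observe that $\Phi(sx)=\Phi(x)$ for $s\in G$. Replace $x$ by $sx$ in $\mathcal I(\kappa,\mu)$, and average over $s$ against a fixed smooth probability density $\vartheta$ of compact support in $G$. The resulting integral over $s$ is
$$\int\vartheta(s)\,\mathcal Ns^3\,h(sx_1/\xi)\,h(sx_2/\xi)\,h(sx_3/\xi')\,e(s\,\mu\cdot x)\,ds.$$
It vanishes unless $x_1,x_2\in\xi\Omega$ and $x_3\in\xi'\Omega$, and it is $O((1+\max_v|\mu\cdot x|_v)^{-b})$. Up to a negligible error, $|\mathcal I(\kappa,\mu)|$ is thus at most a constant times the integral of $|\Phi|$ over those $x$ in these cells for which
$$|\mu\cdot x|_v\lesssim1\qquad\text{for all }v.\tag{8.4}$$

We use the inequality
$$|\Psi(x_1/x_3)\Psi(x_2/x_3)|\le|\Psi(x_1/x_3)|^2+|\Psi(x_2/x_3)|^2.$$
By the symmetry between the indices $1$ and $2$, it is enough to treat the first term. Introduce
$$u=\frac{\kappa_2x_2}{\kappa_1x_1},\qquad t=\frac{x_1}{x_3},\qquad j=\mu_1\kappa_2+\mu_2\kappa_1,\qquad m=\mu_3\kappa_2,\qquad\eta=(MP)^{-1/n}.$$
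Then $t\in M^{1/n}\Omega$, the measure $dx_1\,dx_2\,dx_3$ is comparable with $L^2NP\,d^\times x_1\,d^\times u\,d^\times t$, and
$$\frac{\kappa_2}{x_1}\,\mu\cdot x=j+\frac mt+\mu_2\kappa_1(u-1).$$
Here $|\kappa_2/x_1|_v\asymp\eta$. Since $u\in\mathcal D$, the bounds (8.3) give $|\mu_2\kappa_1(u-1)|_v\lesssim\eta$. So (8.4) implies that
$$|j+m/t|_v\lesssim\eta\qquad\text{for all }v.\tag{8.5}$$

Let $\mathcal J(j,m)$ be the integral of $|\Psi(t)|^2d^\times t$ over the $t\in M^{1/n}\Omega$ that satisfy (8.5). Integrating over $x_1$ and $u$, we obtain from (8.2)
$$\mathcal Q\lesssim1+L^2P\sum_{\kappa,\mu}\mathcal J(j,m),\tag{8.6}$$
where $\mu$ is subject to (8.3) and to the condition $\mu_1\mu_2\ne0$.

We next count the $(\kappa,\mu)$ that give rise to a given pair $(j,m)$. There are $\lesssim1$ choices of $(\kappa_2,\mu_3)$ if $m\ne0$, and $O(N)$ choices if $m=0$. By (8.3) and Lemma 5(a), there are $\lesssim T/L$ choices of $\mu_1$. These choices determine the product $\mu_2\kappa_1$. As this product is not zero, Lemma 5(b) leaves $\lesssim1$ choices of $(\mu_2,\kappa_1)$.

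Suppose first that $jm=0$. Then (8.5) forces $|j|_v,|m|_v\lesssim1$ for all $v$, so there are $\lesssim1$ such pairs. Each has $\mathcal J(j,m)\ll R$, by (3.1). Their contribution to (8.6) is
$$\lesssim L^2P\cdot N(T/L)\cdot R=MN^2P^2TR.\tag{8.7}$$

The pairs with $jm\ne0$ contribute $\lesssim LPT\sum_{j,m}\mathcal J(j,m)$. By (8.3) and the product formula, all of the numbers $|j|_v$ and $|m|_v$ lie between two fixed powers of $T$. At the cost of a factor $\lesssim1$, we may therefore restrict them to dyadic ranges $|j|_v\asymp J_v$ and $|m|_v\asymp I_v$. Put $J=\prod J_v^{n_v}$ and $I=\prod I_v^{n_v}$. Since $|j|_v\lesssim\eta T_v$, we have
$$J\lesssim T/(MP).\tag{8.8}$$

Substitute $t=ym/j$. Then $y$ lies in a cell that depends only on the dyadic ranges. Since
$$j+m/t=(m/t)(1+y)=j(1+1/y),$$
the condition (8.5) gives both
$$|1+y|_v\lesssim P^{-1/n}/I_v\qquad\text{and}\qquad|1+1/y|_v\lesssim\eta/J_v .$$
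Let $\mathcal Y$ be the set of $y$ in the cell that satisfy these conditions. It is independent of $j$ and $m$.

The part of any cell on which $|1+y|_v\le r_v$ for all $v$ has multiplicative measure $O(\prod\min\{1,r_v\}^{n_v})$. Applying this to $y$ and to $1/y$, we find that
$$\int_{\mathcal Y}d^\times y\lesssim\min\Bigl\{\frac1{PI},\ \frac1{MPJ}\Bigr\}.\tag{8.9}$$

Multiplication by a fixed rational integer brings $j$ and $m$ into $\mathfrak O$ without changing $m/j$. So we may apply Lemma 9, with $H=MP$, for each $y\in\mathcal Y$. Use the first bound in (8.9) for the first term of (6.1), and the second bound for the second term. With (8.8), this gives
$$\sum_{j,m}\mathcal J(j,m)\le\int_{\mathcal Y}\sum_{j,m}|\Psi(ym/j)|^2\,d^\times y\lesssim\frac{TR}{MP^2}+\frac{(T+M^2P^2)^{1/2}R^{3/2}}{MP}.$$
Multiplying by $LPT=MNP^2T$, and adding (8.7), we obtain (8.1). $\square$

*Conclusion of the proof of Theorem 3.* If the first alternative of Lemma 10 holds, then $R$ is bounded by the first term of (1.5). Otherwise Lemmas 10 and 11 give
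$$R^3(U^2V)^2\ll T^{4\varepsilon}\Bigl(\bigl(MN^2PT+NT^2/P\bigr)R+NT(T+M^2P^2)^{1/2}R^{3/2}\Bigr).$$
According as the term in $R$ or the term in $R^{3/2}$ is the larger, this bounds $R$ by the second or the third term of (1.5), after renaming $\varepsilon$. This proves Theorem 3. By Sections 4 and 5, it also proves Theorems 1 and 2. $\square$
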